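# Gaps between fractional parts in high dimension, and kissing numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the first $N$ multiples of a point of $(\mathbb R/\mathbb Z)^d$ can have $\exp(d^{1-o(1)})$ distinct Euclidean nearest neighbour distances, and that for almost every point this happens for infinitely many $N$. The known upper bound is $\exp(O(d))$.

## 1. Introduction

Let $\alpha\in\mathbb R^d$, and consider the points $\alpha,2\alpha,\dots,N\alpha$ of $(\mathbb R/\mathbb Z)^d$, where $N\ge2$. Write $\|t\|=\min_{p\in\mathbb Z^d}|t-p|$, with $|\cdot|$ the Euclidean length. The distance from $i\alpha$ to its nearest neighbour is
$$\delta_i:=\min\{\|(i-j)\alpha\|:\ 1\le j\le N,\ j\ne i\}.$$
Let $g_N(\alpha)$ be the number of distinct values among $\delta_1,\dots,\delta_N$, and let $g(d)$ be its maximum over all $\alpha$ and $N$.

The Three Gaps theorem gives $g(1)=3$. In 2008 Biringer and Schmidt [4] proved that $g(d)\le 3^d+1$. In 2014 Balog, Granville and Solymosi [1] related the question to sphere packing and obtained $g(d)\ll(4/3)^d$. Haynes and Marklof [10] showed that $g(2)=5$, and that $g(d)\le\sigma_d+1$ where $\sigma_d$ is the kissing number of $\mathbb R^d$. Recently Shulga [17] proved that $g(3)=9$, matching an example of Dettmann [7].

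All of these general bounds are exponential in $d$, whereas the lower bounds that we know of come from examples in small dimensions. Since the points are just the multiples of one vector, one might hope for a much stronger analogue of the Three Gaps theorem, with a bound polynomial in $d$. We prove that no such analogue exists.

**Theorem 1.** *There is an absolute constant $C$ with the following property. If $d$ is sufficiently large then, for almost every $\alpha\in\mathbb R^d$, there are infinitely many $N$ for which*
$$\log g_N(\alpha)\ \ge\ d\,\exp\!\big(-C(\log d)^{2/3}(\log\log d)^{1/3}\big).$$
*In particular $\log g(d)=d^{1-o(1)}$.*

This falls short of a bound $g(d)\ge e^{cd}$, which we have been unable to prove.

The first step is a converse to the kissing number bound, in which arbitrary arrangements of spheres are replaced by lattice arrangements.

**Theorem 2.** *Suppose that some lattice in $\mathbb R^d$ has $\tau$ shortest non-zero vectors. Then, for almost every $\alpha\in\mathbb R^d$, there are infinitely many $N$ for which*
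$$g_N(\alpha)\ge \tau/4+1,$$
*and for which at least $\tau/16$ distinct values of $\delta_i$ remain after any $cN/\sqrt d$ indices $i$ are discarded. Here $c>0$ is an absolute constant.*

So we need lattices with many shortest vectors. A claimed construction with exponentially many turned out to be invalid (see [2]). In 2026 Laarhoven and Kominers [13] obtained $\log\tau\ge(2-o(1))\sqrt d$, and Bennett, Hhan, Li and Stephens-Davidowitz [3] independently obtained $\log\tau\ge(1-o(1))\sqrt d$. Theorem 1 requires more, and it follows at once from Theorem 2 and the next result.

**Proposition 1.** *There is an absolute constant $C$ such that, for every sufficiently large $d$, some lattice in $\mathbb R^d$ has $\tau$ shortest non-zero vectors, where*
$$\log\tau\ \ge\ d\,\exp\!\big(-C(\log d)^{2/3}(\log\log d)^{1/3}\big).$$

The paper [1] also treats general finite sets $A\subset(\mathbb R/\mathbb Z)^d$. Let $N_a$ denote a nearest neighbour of $a$ in $A$. If $|A+A|\le2|A|$ then, by [1, Theorem 4], one can discard $\epsilon|A|$ points so that the remaining vectors $N_a-a$ take $\ll(4/3)^d\epsilon^{-1}\log(1/\epsilon)$ values. Taking $A=\{\alpha,\dots,N\alpha\}$ and $\epsilon=c/\sqrt d$ in Theorem 2, we deduce:

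**Corollary 1.** *Any function of $d$ that can replace $(4/3)^d$, in either Theorem 3 or Theorem 4 of [1], is at least $\exp(d^{1-o(1)})$.*

An integer $n\ge1$ is a *best denominator* for $\alpha$ if $\|n\alpha\|<\|n'\alpha\|$ whenever $1\le n'<n$. List these as $q_1<q_2<\cdots$. Lagarias [14] showed that $q_{j+M}\ge2q_j$ for all $j$ when $M=2^{d+1}$, and one may also take $M=\sigma_d$ (see [17]). The proof of Theorem 2 shows that $M$ cannot be much smaller.

**Corollary 2.** *There is an integer $M=\exp(d^{1-o(1)})$ such that, for almost every $\alpha\in\mathbb R^d$, we have $q_{j+M}<\frac43q_j$ for infinitely many $j$.*

Here is the idea behind Proposition 1. The lattices in [3] and [13] come from $J$-element subsets of a finite field $V$ that satisfy many common algebraic conditions, such as having the same first few power sums. This device is familiar from complexity theory; see for example [11]. It needs $|V|$ to be at least about $J^2$, and it uses one coordinate for each element of $V$, which explains the $\sqrt d$.

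We also take a large field, but we record a subset only through its projections to certain quotients of $V$, of total size $J^{1+o(1)}$. In section 3 we find quotients that still determine the power sums. In section 4 we show that a short vector of projections always comes from a short vector on $V$. In section 5 we combine these two facts.

It was the nearly optimal hardness theorem of Hair and Sahai [9] for the shortest vector problem that suggested to us that so strong a compression might be possible. We do not use any result from that paper.

## 2. Best approximations and kissing numbers

We first recall why the kissing number gives an upper bound (see [1], [5], [10], [17]), since this shows what has to be constructed. Put $\rho(M):=\min_{1\le n\le M}\|n\alpha\|$, so that $\delta_i=\rho(\max\{i-1,N-i\})$. As $i$ varies, this maximum takes every integer value from $\lfloor N/2\rfloor$ to $N-1$. Hence
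$$g_N(\alpha)=1+\#\{\text{best denominators } n:\ \lfloor N/2\rfloor<n\le N-1\}.\tag{1}$$
If $n<n'$ are both counted here then $n'-n<n$, so $\|(n'-n)\alpha\|>\|n\alpha\|>\|n'\alpha\|$. The shortest representatives of $n\alpha$ and $n'\alpha$ therefore make an angle greater than $\pi/3$, and so $g_N(\alpha)\le\sigma_d+1$.

For the converse we work in the space of lattices, as in [10]. For $T>0$ let
$$\mathcal L(\alpha,T):=\{(T^{1/d}(n\alpha-p),\ n/T):\ n\in\mathbb Z,\ p\in\mathbb Z^d\}.$$
We use the following standard fact (see [12], where equidistribution is proved). *For almost every $\alpha$, and every $T_0$, the lattices $\mathcal L(\alpha,T)$ with $T\ge T_0$ are dense in the space of lattices of covolume $1$ in $\mathbb R^{d+1}$.*

*Proof of Theorem 2.* Let $L$ be the given lattice. By scaling, and adjoining long orthogonal vectors, we may assume that $L$ has rank $d$ and that its shortest vectors have length $1$.

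No shortest vector lies in $2L$, so a random homomorphism $\chi:L\to\mathbb Z/2\mathbb Z$ is non-zero on each of them with probability $\frac12$. Fix $\chi$ so that $\chi(x)=1$ for at least $\tau/2$ shortest vectors $x$.

Choose $\xi$ uniformly from the sphere of radius $\frac14$ in $\mathbb R^d$. If $|z|\ge1$ then $|\xi\cdot z|\le\eta$ with probability $O(\eta\sqrt d)$. Take $\eta=c_1/(\tau\sqrt d)$, with $c_1$ a small absolute constant. Then the expected number of pairs of distinct shortest vectors $x,x'$ with $|\xi\cdot(x-x')|\le\eta$ is at most $\tau/16$. We can therefore fix $\xi$ so that there are at most $\tau/8$ such pairs, and so that the numbers $\xi\cdot x$ are distinct as $x$ runs over the shortest vectors. Considering $\pm x$, we see that these numbers are also non-zero.

Let $x_1,\dots,x_m$ be the shortest vectors with $\chi(x)=1$ and $\xi\cdot x>0$, in increasing order of $\xi\cdot x$. Then $m\ge\tau/4$.

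For small $\epsilon\ge0$ consider the lattices and cylinders
$$\mathcal L_\epsilon:=\{(x-\epsilon j\xi,\ j+\xi\cdot x):\ x\in L,\ j\in\mathbb Z,\ j\equiv\chi(x)\!\!\pmod 2\},$$
$$Z(r):=\{(y,t)\in\mathbb R^d\times\mathbb R:\ |y|\le r,\ |t|\le\tfrac32\}.$$
The non-zero points of $\mathcal L_0$ in $Z(1)$ are those for which $x$ is a shortest vector and $|j|\le1$. As $Z(1)$ is compact, no other pair $(x,j)$ gives a non-zero point of $\mathcal L_\epsilon$ in $Z(1)$ when $\epsilon$ is small.

Among these points, those with $j=0$ have $|y|=1$. Those with $j=1$ have
$$|y|^2=1-2\epsilon\,\xi\cdot x+\epsilon^2/16,$$
and for small $\epsilon>0$ this is less than $1$ exactly when $x$ is one of the $x_i$. Those with $j=-1$ are the negatives of those with $j=1$.

Fix such an $\epsilon$. Then there is an $r<1$ for which $\mathcal L_\epsilon$ has the following property.

$(*)$ *The lattice meets $Z(r)$ exactly in $0$ and points $\pm(y_i,t_i)$, $1\le i\le m$, where*
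$$r>|y_1|>\dots>|y_m|,\qquad 1<t_1<\dots<t_m<\tfrac43.$$
*Moreover, with $t_{m+1}:=\frac75$, we have $t_{i+1}-t_i>\eta$ for at least $\tau/8$ values of $i$.*

All the inequalities are strict, and no lattice point lies on the boundary of $Z(r)$. So $(*)$ holds for every lattice close enough to $\mathcal L_\epsilon$. Choose $\lambda$ so that $\lambda\mathcal L_\epsilon$ has covolume $1$. For almost every $\alpha$ there are then arbitrarily large $T$ for which $\lambda^{-1}\mathcal L(\alpha,T)$ satisfies $(*)$.

For such a $T$ put $Q=\lambda T$ and $\kappa=\lambda T^{-1/d}$. Property $(*)$ says that the numbers $n_i=Qt_i$, for $1\le i\le m$, are integers with $\|n_i\alpha\|=\kappa|y_i|$. It also says that $\|n\alpha\|>\kappa r$ for every other integer $n$ with $1\le n\le 3Q/2$. Thus $n_1,\dots,n_m$ are consecutive best denominators in $(Q,4Q/3)$. Taking $N=\lfloor3Q/2\rfloor$, we get $g_N(\alpha)\ge m+1$ from (1).

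Finally, if $Qt_i\le M<Qt_{i+1}$ then $\delta_{M+1}=\rho(M)=\|n_i\alpha\|$. So at least $\tau/8$ of the distances each occur for at least $\eta Q\ge2\eta N/3$ indices. Discarding $\eta\tau N/24=c_1N/(24\sqrt d)$ indices eliminates at most $\tau/16$ of these distances. $\square$

*Deduction of Corollary 2.* Apply this proof to the lattice of Proposition 1, and take $M=m-1$. $\square$

## 3. Separating the points of a small set

Let $V$ be a finite abelian group and $H$ a subgroup. A *weight* on $V/H$ is an integer-valued function $\nu$ on the cosets of $H$, and its *size* is $|\nu|:=\sum_y|\nu(y)|$. If $A$ is another subgroup, the *projection* $\nu/A$ is the weight on $V/(H+A)$ obtained by summing $\nu$ over each coset of $H+A$. Evidently $|\nu/A|\le|\nu|$.

An element $x$ of a set $S\subset V$ is *$A$-isolated in $S$* if $(x+A)\cap S=\{x\}$. A list of subgroups $A_1,\dots,A_D$, with repetitions allowed, is *$(M,\epsilon)$-separating* if the following holds. For every $S\subset V$ with $|S|\le M$, there are at most $\epsilon D|S|$ pairs $(x,r)$ such that $x\in S$ is not $A_r$-isolated in $S$.

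Suppose that $S$ is a union of cosets of $H$. Whether $x$ is $A$-isolated in $S$ then depends only on the coset $y=x+H$, so we may speak of isolated cosets. The bound in the definition continues to hold if we count cosets instead of elements. If $y$ is $A$-isolated then it is the only coset of $H$ in $S$ that lies in $y+A$. In particular, if $S$ is the union of the cosets on which $\nu\ne0$, then
$$(\nu/A)(y+A)=\nu(y)\quad\text{whenever } y \text{ is $A$-isolated in } S.\tag{2}$$

Our separating lists come from the expanders that Guruswami, Umans and Vadhan [8] built from the codes of Parvaresh and Vardy [15]. Let $q$ and $h$ be powers of $2$. Let $E\in\mathbb F_q[X]$ be irreducible of degree $K$, and let $V$ be the field $\mathbb F_q[X]/(E)$. For $x\in V$ let $x^{[i]}$ be the polynomial of degree $<K$ that represents $x^{h^i}$. For $m\ge1$ and $\theta\in\mathbb F_q$ define
$$\Gamma_{m,\theta}(x):=\big(x^{[0]}(\theta),\dots,x^{[m-1]}(\theta)\big)\in\mathbb F_q^m.$$
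Since the characteristic is $2$, this is a homomorphism of additive groups.

**Lemma 1.** (a) *If $S\subset V$ and $|S|\le h^m$, then there are at most $2mhK|S|$ pairs $(x,\theta)\in S\times\mathbb F_q$ for which $\Gamma_{m,\theta}(x)=\Gamma_{m,\theta}(x')$ for some other $x'\in S$.*

(b) *Suppose that $mhK\le q$, and that $\mu$ is a weight on $V$ with $\mu/\ker\Gamma_{m,\theta}=0$ for every $\theta$. Then $\sum_x\mu(x)x^j=0$ in $V$ for $0\le j<h^m$.*

Part (a) is the expansion theorem of [8]. We give a short proof because (b) comes from the same polynomials.

*Proof.* For $0\le j<h^m$, with digits $j_0,\dots,j_{m-1}$ in base $h$, put $F_{x,j}:=\prod_i(x^{[i]})^{j_i}$. This polynomial has degree $<mhK$ and represents $x^j$. Its value at $\theta$ depends only on $j$ and $\Gamma_{m,\theta}(x)$.

For (a), let $\Delta$ be the determinant of the matrix $(F_{x,j})$, where $x\in S$ and $0\le j<|S|$. Modulo $E$ this is a Vandermonde determinant, so $\Delta\ne0$. Also $\deg\Delta\le mhK|S|$.

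Given $\theta$, pick one row in each fibre of $\Gamma_{m,\theta}$ and subtract it from the other rows in that fibre. This makes $|S|-|\Gamma_{m,\theta}(S)|$ rows divisible by $X-\theta$. Hence
$$\sum_{\theta}\big(|S|-|\Gamma_{m,\theta}(S)|\big)\le mhK|S|.$$
A fibre with $f\ge2$ elements contributes $f-1\ge f/2$ to this sum, and (a) follows.

For (b), the polynomial $\sum_x\mu(x)F_{x,j}$ has degree $<q$ and vanishes at every $\theta\in\mathbb F_q$, so it is zero. Now reduce modulo $E$. $\square$

## 4. Recovering a weight from its projections

A very large weight can have very small projections, because of cancellation. In this section we show that, for separating lists, the same projections must then also come from a small weight. The argument is in the spirit of the agreement test of Raz and Safra [16], and of the decoding of expander codes [18]. Here $V$ may be any finite abelian group.

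**Lemma 2.** *Let $A_1,\dots,A_D$ be $(M,\epsilon)$-separating, with $\epsilon<1$. Let $\nu$ be a weight on $V/H$ with $|H||\nu|\le M$. If $\nu/A_r=0$ for every $r$, then $\nu=0$.*

*Proof.* Otherwise the union $S$ of the cosets on which $\nu\neq0$ is non-empty, and has at most $M$ elements. One of these cosets is then $A_r$-isolated in $S$ for some $r$, which contradicts (2). $\square$

**Lemma 3.** *Let $A_1,\dots,A_D$ be $(M,\epsilon)$-separating, with $\epsilon<\frac18$ and each $|A_r|\le a$. For each $r$ let $\nu_r$ be a weight on $V/(H+A_r)$. Suppose that*
$$\nu_r/A_s=\nu_s/A_r\ \text{ for all } r,s,\qquad\text{and}\qquad a^2|H|\sum_r|\nu_r|\le M.$$
*Then there is a weight $\mu$ on $V/H$ such that $\mu/A_r=\nu_r$ for every $r$, and*
$$|\mu|\le\frac1{(1-8\epsilon)D}\sum_r|\nu_r|.$$

*Proof.* Suppose that the $\nu_r$ are not all zero. We claim that there are an $x\in V$ and a sign such that, for at least $(1-4\epsilon)D$ values of $t$, the number $\nu_t(x+H+A_t)$ is non-zero and has that sign.

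The claim implies the lemma. Take the weight on $V/H$ that equals $\pm1$ at $x+H$, with the given sign, and vanishes elsewhere. Subtracting its projections from the $\nu_t$ lowers $\sum_t|\nu_t|$ by at least $(1-4\epsilon)D-4\epsilon D=(1-8\epsilon)D$, and preserves the hypotheses. We repeat this until nothing is left, and let $\mu$ be the sum of the weights used.

To prove the claim, let $Y_r$ be the set of cosets on which $\nu_r\ne0$, and let $S_r\subset V$ be their union. All of the sets $S_r$ and $S_t+A_r$ have at most $M$ elements.

If $y\in Y_r$ is $A_s$-isolated in $S_r$ then, by (2),
$$(\nu_s/A_r)(y+A_s)=(\nu_r/A_s)(y+A_s)=\nu_r(y).$$
We can therefore choose a *partner* $p_{rs}(y)\in Y_s$, contained in $y+A_s$, at which $\nu_s$ has the same sign as $\nu_r(y)$. The cosets $y+A_s$ arising from different isolated $y$ are disjoint, so $p_{rs}$ is injective. Also $y+A_s=p_{rs}(y)+A_r$ is one of the at most $|Y_s|$ cosets of $H+A_r+A_s$ that make up $S_s+A_r$.

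There are $D^2\sum_r|Y_r|$ quadruples $(r,y,s,t)$ with $y\in Y_r$. Call one *good* if

1. $y$ is $A_s$-isolated in $S_r$;
2. $y$ is $A_t$-isolated in $S_r$;
3. $p_{rs}(y)$ is $A_t$-isolated in $S_s$;
4. $y+A_t$ is $A_s$-isolated in $S_t+A_r$.

Each of these conditions is the first to fail for at most $\epsilon D^2\sum_r|Y_r|$ quadruples. For conditions 1 and 2 this is the definition of a separating list. For condition 3, fix $r$ and $s$. Since $p_{rs}$ is injective, at most $\epsilon D|Y_s|$ pairs $(y,t)$ fail. For condition 4, fix $r$ and $t$. The map $y\mapsto y+A_t$ is injective on those $y$ that satisfy condition 2, so at most $\epsilon D|Y_t|$ pairs $(y,s)$ fail.

Hence there are $r,y,s$ such that $(r,y,s,t)$ is good for at least $(1-4\epsilon)D$ values of $t$. Put $y'=p_{rs}(y)$. The sets $y$ and $y'$ are cosets of $H+A_r$ and $H+A_s$ inside a single coset of $H+A_r+A_s$, so they have a common element $x$.

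Let $t$ be good, and put $z=p_{st}(y')$, which is defined by condition 3. Then $\nu_t(z)$ has the same sign as $\nu_r(y)$. As $z$ is a coset of $H+A_t$ inside $x+H+A_s+A_t$, it contains $x+b$ for some $b\in A_s$. Now $x\in y+A_t$, and $x+b\in S_t\subset S_t+A_r$, so condition 4 forces $b=0$. Therefore $z=x+H+A_t$, which proves the claim. $\square$

We now iterate. Take $k$ lists $A_{i,1},\dots,A_{i,D}$, for $1\le i\le k$. For $\mathbf r\in\{1,\dots,D\}^j$ with $0\le j\le k$, put
$$H_{\mathbf r}:=A_{1,r_1}+\dots+A_{j,r_j}.$$

**Proposition 2.** *Suppose that each of the $k$ lists is $(M,\epsilon)$-separating, that $(1-8\epsilon)D\ge1$, and that every $|A_{i,r}|\le a$. Let $\mu_0$ be a weight on $V$, and put*
$$W=\sum_{\mathbf r\in\{1,\dots,D\}^k}|\mu_0/H_{\mathbf r}|.$$
*If $a^{k+1}W\le M$, then there is a weight $\mu$ on $V$ with $\mu/H_{\mathbf r}=\mu_0/H_{\mathbf r}$ for all these $\mathbf r$, and*
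$$|\mu|\le(1-8\epsilon)^{-k}D^{-k}W.$$

*Proof.* Consider a family of weights $\nu_{\mathbf r}$ on $V/H_{\mathbf r}$, indexed by $\{1,\dots,D\}^j$. Call it *consistent* if
$$\nu_{\mathbf r}/A_{i,s_i}=\nu_{\mathbf s}/A_{i,r_i}$$
whenever $\mathbf r$ and $\mathbf s$ differ in the $i$th coordinate only. The projections of $\mu_0$ form a consistent family with $j=k$.

Suppose that we have a consistent family at level $j\ge1$, of total size at most $W$. For each $\mathbf r\in\{1,\dots,D\}^{j-1}$ apply Lemma 3, with $H=H_{\mathbf r}$ and the $j$th list. This gives a weight $\nu_{\mathbf r}$ with $\nu_{\mathbf r}/A_{j,t}=\nu_{(\mathbf r,t)}$ for every $t$. The total size goes down by a factor of at least $(1-8\epsilon)D$.

The new family is consistent. Indeed, if $\mathbf r$ and $\mathbf s$ differ in the $i$th coordinate only, then
$$\nu:=\nu_{\mathbf r}/A_{i,s_i}-\nu_{\mathbf s}/A_{i,r_i}$$
is a weight of size at most $W$, on the quotient of $V$ by a subgroup of order at most $a^j$. Consistency at level $j$ gives $\nu/A_{j,t}=0$ for every $t$, and so $\nu=0$ by Lemma 2.

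After $k$ steps we are left with a single weight $\mu$ on $V$, which has the required properties. $\square$

## 5. Many shortest vectors

*Proof of Proposition 1.* Let $\ell$ be a sufficiently large integer, and let $u$ be an integer with $2^u\ge\ell^6$. We choose both at the end. Put
$$q=2^{u\ell},\qquad h=q/2^u,\qquad K=10\ell^2,\qquad k=9\ell,\qquad a=q^\ell=2^{u\ell^2},$$
$$M=a^{10\ell-11},\qquad J=a^{\ell-22}.$$
Let $V$ be the field of section 3, so that $|V|=q^K=a^{10\ell}$.

*The subgroups.* For each $\theta\in\mathbb F_q$ choose additive subgroups
$$A_\theta\subset\ker\Gamma_{K-\ell,\theta}\ \text{ of order } a,\qquad B_\theta\subset\ker\Gamma_{\ell^2,\theta}\ \text{ of order } a^k.$$
This is possible because the two kernels have index at most $q^{K-\ell}=a^{10\ell-1}$ and $q^{\ell^2}=a^\ell$ respectively. We have $h^{K-\ell}\ge a^{10\ell-1}2^{-uK}=M$. So, by Lemma 1(a), the list of the $A_\theta$ is $(M,2K^2/2^u)$-separating. The same holds for its image under any automorphism of the additive group of $V$.

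Take such automorphisms $\phi_1,\dots,\phi_k$. For each $\theta$ take an ordered basis of $B_\theta$ over $\mathbb F_2$, and cut it into $k$ equal parts. This gives $B_\theta=B_{\theta,1}\oplus\dots\oplus B_{\theta,k}$, with each summand of order $a$.

Our $i$th list consists of every $\phi_i(A_\theta)$, repeated $2^u-1$ times, together with every $B_{\theta,i}$, taken once. It has length $D=2^uq$, and it is $(M,\epsilon)$-separating with
$$\epsilon=(2K^2+1)/2^u=O(\ell^{-2}).$$
As $\ell$ is large, we have
$$(1-8\epsilon)^{-k}\le\tfrac{16}{15},\qquad P:=D^k=a^9q^9\le a^{10},\qquad a^{k+1}JP\le M.\tag{3}$$
From now on $\mathbf r$ runs over $\{1,\dots,D\}^k$. Each $B_\theta$ is one of the $P$ subgroups $H_{\mathbf r}$.

We need the quotients $V/H_{\mathbf r}$ to be small on average. To arrange this, choose the automorphisms and the bases uniformly and independently at random. For fixed $\mathbf r$, the group $H_{\mathbf r}$ is then the image of a fixed $\mathbb F_2$-space of order $a^k$ under a random linear map.

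The image of a given non-zero element is a sum of independent terms, one for each automorphism or basis involved. At least one term is uniformly distributed on the non-zero elements of $V$ or of some $B_\theta$. So the image is zero with probability at most $1/(a^k-1)$, and the kernel has expected order at most $2$. The expected order of $V/H_{\mathbf r}$ is therefore at most $2|V|/a^k=2a^\ell$. We fix a choice for which
$$d_0:=\sum_{\mathbf r}|V/H_{\mathbf r}|\le2Pa^\ell\le2a^{\ell+10}.\tag{4}$$

*The lattice of projections.* For a weight $\mu$ on $V$ let
$$\Phi(\mu):=(\mu/H_{\mathbf r})_{\mathbf r}\in\mathbb Z^{d_0},$$
and let $\Lambda$ be the image of $\Phi$. For $v\in\mathbb Z^{d_0}$ write $|v|_1$ for the sum of the absolute values of its entries, and $|v|_2$ for its Euclidean length. Then $|v|_1\le|v|_2^2$. By (3) and Proposition 2,
$$\text{if } v\in\Lambda \text{ and } |v|_1\le JP,\ \text{ then } v=\Phi(\mu) \text{ for some } \mu \text{ with } |\mu|\le\frac{16\,|v|_1}{15P}.\tag{5}$$

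We have $\ell^2hK\le q$ and $h^{\ell^2}=a^{\ell-1}>2J$. Since every $B_\theta$ occurs among the $H_{\mathbf r}$, Lemma 1(b) shows that the power sums
$$s_j(\Phi(\mu)):=\sum_x\mu(x)x^j\in V,\qquad 0\le j<2J,$$
are well-defined homomorphisms on $\Lambda$. They satisfy $s_{2j}=s_j^2$. The non-vanishing of Vandermonde determinants gives the usual BCH bound: for any integer $R\le 2J$,
$$\text{if } |\mu|\le R \text{ and } s_j(\Phi(\mu))=0 \text{ for } 0\le j<R,\ \text{ then every } \mu(x) \text{ is even}.\tag{6}$$

The power sums say nothing about even weights, so we add one more condition. Let $\mathcal B$ be the set of non-zero vectors $\Phi(\mu)$ with $|\mu|\le4J/15$. Then $|\mathcal B|\le X:=(3|V|)^{4J/15}$. Take a prime $p$ with $X<p\le2X$.

The entries of a vector in $\mathcal B$ are less than $p$ in absolute value, so the vector is non-zero modulo $p$. A random homomorphism $\mathbb Z^{d_0}\to\mathbb Z/p\mathbb Z$ therefore vanishes on it with probability $1/p$. Hence there is a homomorphism $\psi:\mathbb Z^{d_0}\to\mathbb Z/p\mathbb Z$ that vanishes nowhere on $\mathcal B$.

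*The short vectors.* Consider the sets $T\subset V$ with $J$ elements, no two of which are congruent modulo any $H_{\mathbf r}$. When we choose the elements one at a time, at most $JPa^k\le|V|/2$ choices are forbidden at each step. So there are at least $(|V|/2J)^J$ such sets.

For each of them, $v_T:=\Phi(1_T)$ has $JP$ entries equal to $1$ and all other entries $0$. Different sets give different vectors, by (6) with $R=2J$.

Now let $R=\lfloor16J/15\rfloor$. Classify the sets $T$ by the values of $\psi(v_T)$ and of $s_j(v_T)$ for odd $j<R$. The number of classes is at most
$$p\,|V|^{8J/15}\le(2|V|^{4/5})^J.$$
So some class $\mathcal T$ satisfies
$$|\mathcal T|\ge\Big(\frac{|V|^{1/5}}{4J}\Big)^J=\Big(\frac{a^{\ell+22}}4\Big)^J\ge e^J.$$

Let $L\subset\mathbb Z^{d_0}$ be the lattice generated by the $v_T$ with $T\in\mathcal T$. We show that all of these generators are shortest vectors of $L$. That is, we show that $|v|_2^2\ge JP$ for every non-zero integer combination $v=\sum_{T\in\mathcal T}c_Tv_T$.

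First suppose that $\sum c_T\ne0$. For each $\mathbf r$, the entries of $v$ indexed by $V/H_{\mathbf r}$ add up to $J\sum c_T$. Hence $|v|_2^2\ge|v|_1\ge JP$.

Now suppose that $\sum c_T=0$. Then $\psi(v)=0$, $s_0(v)=0$, and $s_j(v)=0$ for odd $j<R$. Using $s_{2j}=s_j^2$, we get $s_j(v)=0$ for all $j<R$.

Assume that $|v|_2^2<JP$. By (5), $v=\Phi(\mu)$ for some $\mu$ with $|\mu|\le R$, and by (6) this $\mu$ is even. So $v=2v'$ for some non-zero $v'\in\Lambda$, and
$$|v'|_1\le|v'|_2^2<JP/4.$$
A second application of (5) shows that $v'\in\mathcal B$. As $p$ is odd, $\psi(v)=2\psi(v')\ne0$, which is a contradiction. Thus $L$ has at least $e^J$ shortest vectors.

*The parameters.* Given a large $d$, take $u=\lceil6\log_2\log_2d\rceil$. Let $\ell$ be the largest integer for which $2\cdot2^{u\ell^2(\ell+10)}\le d$. Then $\ell\sim((\log_2d)/u)^{1/3}$, so $\ell$ is large and $2^u\ge\ell^6$. By (4) we have $d_0\le d$, so $L$ is a lattice in $\mathbb R^d$.

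Both $\log_2d$ and $\log_2J$ are equal to $u\ell^3+O(u\ell^2)$. Therefore
$$\log(d/J)\ll u\ell^2\ll(\log d)^{2/3}(\log\log d)^{1/3},$$
and the result follows since $\log\tau\ge J$. $\square$

**Example.** In any dimension where the kissing number is attained by a lattice, Theorem 2 determines $g(d)$ to within a factor of $4$. The $E_8$ and Leech lattices attain $\sigma_8=240$ and $\sigma_{24}=196560$ (see [6]), so
$$61\le g(8)\le241,\qquad 49141\le g(24)\le196561.$$

## References

[1] A. Balog, A. Granville and J. Solymosi, *Gaps between fractional parts, and additive combinatorics*, Q. J. Math. **68** (2017).

[2] H. Bennett, A. Golovnev and N. Stephens-Davidowitz, *Difficulties constructing lattices with exponential kissing number from codes*, IEEE Trans. Inform. Theory (2025).

[3] H. Bennett, M. Hhan, Z. Li and N. Stephens-Davidowitz, *Lattices with large kissing number from local density*, arXiv:2610.14380.

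[4] I. Biringer and B. Schmidt, *The three gap theorem and Riemannian geometry*, Geom. Dedicata **136** (2008).

[5] N. Chevallier, *Distances dans la suite des multiples d'un point du tore à deux dimensions*, Acta Arith. **74** (1996), 47–59.

[6] J. H. Conway and N. J. A. Sloane, *Sphere packings, lattices and groups*, 3rd ed., Springer, 1999.

[7] C. P. Dettmann, *Kronecker sequences with many distances*, Exp. Math. (2025).

[8] V. Guruswami, C. Umans and S. Vadhan, *Unbalanced expanders and randomness extractors from Parvaresh–Vardy codes*, J. ACM **56** (2009).

[9] I. M. Hair and A. Sahai, *Resolving the hardness of approximation factor for the Euclidean shortest vector problem and more*, arXiv:2612.12869.

[10] A. Haynes and J. Marklof, *A five distance theorem for Kronecker sequences*, Int. Math. Res. Not. (2022); arXiv:2009.08444.

[11] S. Khot, *Hardness of approximating the shortest vector problem in lattices*, J. ACM **52** (2005).

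[12] D. Kleinbock, R. Shi and B. Weiss, *Pointwise equidistribution with an error rate and with respect to unbounded functions*, Math. Ann. **367** (2017).

[13] T. Laarhoven and S. D. Kominers, *A lattice family with kissing numbers $\tau(\mathcal L_n)\ge e^{2\sqrt n}$*, arXiv:2609.13608.

[14] J. C. Lagarias, *Best simultaneous Diophantine approximations I*, Trans. Amer. Math. Soc. **272** (1982).

[15] F. Parvaresh and A. Vardy, *Correcting errors beyond the Guruswami–Sudan radius in polynomial time*, Proc. 46th FOCS (2005).

[16] R. Raz and S. Safra, *A sub-constant error-probability low-degree test, and a sub-constant error-probability PCP characterization of NP*, Proc. 29th STOC (1997).

[17] N. Shulga, *Nine-distance theorem and growth of best-approximation denominators*, arXiv:2608.01443.

[18] M. Sipser and D. A. Spielman, *Expander codes*, IEEE Trans. Inform. Theory **42** (1996).
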